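\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=2.5cm, right=2.5cm, top=2.5cm, bottom=2.5cm]{geometry}

\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\title{Integrable potentials for the asymmetric top in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all smooth potentials on $SO(d)$ in which a $d$-dimensional rigid body is integrable with integrals polynomial in momenta, provided that its mass tensor has at least three distinct eigenvalues. They are exactly the quadratic potentials of Reyman and Bogoyavlenskij, so every such integrable top is a reduction of the period-one matrix dressing chain. The degrees of the integrals are arbitrary, and non-commutative integrability is allowed. A similar classification is given for diagonal inertia operators with distinct eigenvalues. The main tool is a version of Poincar\'e's obstruction to integrability for totally geodesic submanifolds, which need not be invariant under the motion.
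\end{abstract}

\maketitle

\section{Introduction}

Since the work of Euler, Lagrange and Kovalevskaya, one of the main questions of rigid body dynamics has been to find the force fields in which a top is integrable. The known answers usually require a dynamical symmetry of the body. The exception is the field with quadratic potential, where the body may be arbitrary. This was found by de Brun \cite{Brun} for axisymmetric fields, and by Reyman \cite{Reyman} and Bogoyavlenskij \cite{Bogo} for all quadratic potentials and in all dimensions $d$. If $g\in SO(d)$ is the position of the body and $J$ is its mass tensor, the potential energy in such a field is
\begin{equation}\label{quad}
V(g)=\tfrac12\tr (Jg^{-1}Ag)+\const,\qquad A=A^\top .
\end{equation}
Recently Adler and Veselov \cite{AV} identified this system with a real reduction of the period-one dressing chain for matrix Schr\"odinger operators, and showed that its solutions give maximally finite-gap operators.

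Results in the opposite direction go back to Poincar\'e \cite{Poincare}. In dimension three, non-integrability was proved for the heavy top by Kozlov and Ziglin, and for the Kirchhoff equations by Kozlov and Onishchenko, see \cite{Kozlov83, Kozlov24, KO, MP, Ziglin}. These works treat given finite-parameter families of Hamiltonians. For $d\geq4$ several integrable symmetric tops have been constructed (see \cite{Belyaev, Ratiu, RSTS} and the recent paper \cite{DGJ}), but we know of no classification which covers arbitrary potentials.

The aim of this paper is to prove the converse of the Reyman--Bogoyavlenskij theorem in every dimension. We show that \emph{if $J$ has at least three distinct eigenvalues, then the top in a smooth potential $V$ is integrable with integrals polynomial in momenta if and only if $V$ has the form (\ref{quad})} (Theorem~\ref{main}). No symmetry or analyticity of $V$ is assumed, and there is no bound on the degrees of the integrals. The Lagrange top and its multidimensional versions \cite{Belyaev, Ratiu} show that two distinct eigenvalues are not enough. We also show that a diagonal inertia operator on $so(d)$ with distinct eigenvalues admits a non-constant integrable potential only if it is of Manakov's type \cite{Manakov}, and that the potential is then again quadratic (Theorem~\ref{general}).

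The main difficulty is in the case $d\geq 4$. Poincar\'e's method requires the resonant Fourier coefficients of $V$ on the invariant tori of the free top, and these are governed by spectral curves of high genus. The free top contains many three-dimensional Euler tops, but a general potential pushes the body out of them, and the integrals may be dependent along them. We prove that Poincar\'e's obstruction can nevertheless be computed on these subsystems. This is a general fact about totally geodesic submanifolds (Theorem~\ref{restriction}), and it needs no information about the geodesic flow of the ambient manifold.

In Section 4 we find all potentials for which the obstruction vanishes on the Euler top. In Sections 5 and 6 the three-dimensional conditions are put together by means of representation theory. We conclude with some open questions.

\section{Top in a potential field and polynomial integrability}

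Let $d\geq3$ and $\Omega=g^{-1}\dot g\in so(d)$. We consider the system on $T^*SO(d)$ with the Hamiltonian
\begin{equation}\label{ham}
H=\frac12\sum_{i<j}\frac{M_{ij}^2}{I_{ij}}+V(g),\qquad M_{ij}=I_{ij}\Omega_{ij},\quad I_{ij}=I_{ji}>0,
\end{equation}
where $V$ is a real $C^\infty$ function. For the rigid body with mass tensor $J=\diag(J_1,\dots,J_d)$ we have $M=J\Omega+\Omega J$, that is, $I_{ij}=J_i+J_j$.

Let $\alpha,\beta$ be real diagonal matrices, and let
\begin{equation}\label{manakov}
I_{ij}=\frac{\alpha_i-\alpha_j}{\beta_i-\beta_j},\qquad V=\tfrac12\tr(\beta P)+\const,\qquad P=g^{-1}Ag,
\end{equation}
with a real symmetric $A$. The rigid body in the potential (\ref{quad}) corresponds to $\alpha=J^2$, $\beta=J$. The equations of motion
\begin{equation}\label{motion}
\dot M=[M,\Omega]-[P,\beta],\qquad \dot P=[P,\Omega]
\end{equation}
have the Lax form $\dot{\mathcal L}=[\mathcal L,\Omega-\mu\beta]$ with $\mathcal L=P+\mu M-\mu^2\alpha$. We use the theorem of Reyman and Bogoyavlenskij in the following form \cite{Bogo, Reyman, RSTS}: \emph{for generic $\alpha$ and $A$, the coefficients of $\det(\mathcal L-\lambda)$ contain $d(d-1)/2$ independent functions in involution on $T^*SO(d)$.}

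Now let $H=T+V$ be any natural Hamiltonian on a connected Riemannian manifold $Q$. By a \emph{polynomial integral} we mean an integral on $T^*Q$ which is polynomial in momenta with smooth coefficients (see \cite{BMMT} for a discussion of this class). We call the system \emph{polynomially integrable} if, on a dense subset of $T^*Q$, the common kernel of the differentials of all its polynomial integrals is isotropic.

This holds if the system is Liouville integrable with polynomial integrals. It also holds if the system is integrable with such integrals in the non-commutative sense \cite{MF}.

\section{Poincar\'e's obstruction on totally geodesic submanifolds}

Let $S\subset Q$ be a compact connected totally geodesic submanifold of codimension $k\geq0$ with trivial normal bundle. Denote by $T_S$ the Hamiltonian of its geodesic flow on $T^*S$, and by $V_S$ the restriction of $V$. We do not assume that the force is tangent to $S$.

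We call a smooth integral $\varphi$ of the geodesic flow of $S$ \emph{admissible} if, for a dense set of $x\in T^*S$, the closure of the trajectory of $x$ is invariant under the Hamiltonian flow of $\varphi$. The Hamiltonian vector field of $\varphi$ is denoted by $X_\varphi$.

\begin{theorem}\label{restriction}
Suppose that $H=T+V$ is polynomially integrable on $T^*Q$. Then there is a function $\Delta\not\equiv0$ on $T^*S$, polynomial in momenta, whose zero set is invariant under the geodesic flow, such that
\begin{equation}\label{poincare}
\oint\{\varphi,V_S\}\,dt=0
\end{equation}
for every admissible $\varphi$ and every periodic trajectory of this flow on which $\Delta\neq0$.
\end{theorem}

For $S=Q$ this is essentially Poincar\'e's classical condition \cite{Poincare, Kozlov83}. In general we use a high-energy limit in which the trajectories are also pressed to $S$.

Identify a neighbourhood of $S$ with a neighbourhood of the zero section in $S\times\mathbb R^k$ by the normal exponential map. Let $q\in S$, $y\in\mathbb R^k$, and let $p,\eta$ be the conjugate momenta. Since $S$ is totally geodesic,
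\[
T=T_S(q,p)+O(|y|^2|p|^2+|y||p||\eta|+|\eta|^2).
\]
Make the substitution
\begin{equation}\label{scale}
(q,y,p,\eta)\to(q,\ \delta Y,\ \delta^{-1/2}p,\ \delta^{1/2}\Pi),\qquad\delta>0,
\end{equation}
and write $x=(q,p)$, $Z=(Y,\Pi)$, $z=(x,Z)$, $\pi(z)=x$. Up to constant factors, the Hamiltonian and the symplectic form become
\begin{equation}\label{scaled}
H_\delta=T_S(x)+\delta V_S(q)+\delta^2H'(z,\delta),\qquad
\omega_\delta=\omega_S+\delta^2\,d\Pi\wedge dY .
\end{equation}
Here $H'$ is smooth up to $\delta=0$, and $H'(z,0)$ is a polynomial of degree at most 2 in $Z$. Hence the corresponding flow $\Psi^t_\delta$ is smooth in $\delta$ up to $\delta=0$, and along it
\begin{equation}\label{xdot}
\dot x=X_{T_S}+\delta X_{V_S}+O(\delta^2).
\end{equation}
The \emph{limit flow} $\Psi_0^t$ on $T^*S\times\mathbb R^{2k}$ covers the geodesic flow of $S$ and is affine in $Z$, so it is complete. The point of the scaling (\ref{scale}) is that the potential enters (\ref{scaled}) at the order $\delta$, while the normal variables enter only at the order $\delta^2$.

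The parts of a polynomial integral which are even and odd in momenta are again integrals. We call even and odd integrals \emph{pure}. We will see that a non-zero pure integral $F$ cannot vanish to infinite order at $y=0$. Therefore (\ref{scale}) turns it into $\delta^{\nu/2}F^\delta(z)$, where $\nu\in\mathbb Z$, the function $F^\delta$ is smooth up to $\delta=0$, and $F^0\not\equiv0$. The function $F^0$ is an integral of the limit flow and is polynomial in $(p,Z)$.

The limits of independent integrals may be dependent. To repair this we need a smooth version of Ziglin's lemma \cite{Ziglin}. We obtain it by counting leading monomials, as in \cite{KK}; a related count of dimensions for polynomial integrals is used in \cite{Matveev}.

Fix coordinates $q$ on $S$ which are centred and orthonormal at some point. Order the monomials $q^ay^bp^{a'}\eta^{b'}$ first by the weight $2|b|+|b'|-|a'|$, then by $|a|$, and then lexicographically. The smallest monomial in the Taylor series of $F$ at $q=y=0$ is its \emph{leading monomial}, and the vector $(a,b,a',b')$ is the \emph{exponent} of $F$.

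\begin{lemma}\label{count}
(a) A non-zero polynomial integral $F$ of degree at most $D$ is not flat at any point, and its leading monomial has total degree at most $4D$.

(b) If the exponents of the elements of a linear space of polynomial integrals span a subspace of dimension $N$, then its elements of degree at most $D$ form a space of dimension $O(D^N)$.

(c) Polynomial integrals $F_1,\dots,F_N$ with linearly independent exponents have independent differentials at some point. If they are pure, the same holds for $F_1^0,\dots,F_N^0$.
\end{lemma}

\begin{proof}
First let $f\not\equiv 0$ be a polynomial integral of degree at most $D$ of a geodesic flow. If $f$ is flat at one point of a cotangent fibre, then it is flat on the whole fibre, being polynomial. It is then flat along all trajectories through this fibre. So the set of base points over which $f$ is flat is open. It is also closed, hence empty.

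In coordinates $q$ orthonormal at the origin, the geodesic vector field is $p\cdot\partial_q$ plus terms which do not lower the order in $q$. So the part of $f$ of the lowest order in $q$ is annihilated by $p\cdot\partial_q$. The operators $p\cdot\partial_q$ and $q\cdot\partial_p$ generate $sl_2$, and highest weights are non-negative. Hence the degree of this part in $q$ does not exceed its degree in $p$, and $f$ vanishes to order at most $D$ in the coordinates. Both arguments apply without change to integrals of the limit flow which are polynomial in $(p,Z)$.

To prove (a), we may assume that $F$ is pure when estimating the leading monomial. The part of $F$ of the highest degree in momenta is an integral of the geodesic flow of $Q$. So $F$ is nowhere flat, and it contains a monomial with $|a|+|b|\leq D$, whose weight is at most $3D$. The leading monomial therefore has $|b|\leq2D$. The Taylor series of $F^0$ is non-zero, so it consists of the terms of $F$ of the lowest weight. Thus $F$ and $F^0$ have the same leading monomial, and $|a|\leq D$ in it. Since $|a'|+|b'|\leq D$, we get (a).

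The dimension of a space of integrals of bounded degree is the number of distinct exponents in it, so (b) follows from (a).

For (c), choose $N$ variables $\zeta_j$ for which the corresponding minor of the matrix of exponents is non-zero. The leading term of $\det(\zeta_j\,\partial F_i/\partial\zeta_j)$ is the product of this minor and the leading terms of the $F_i$, so the determinant is not identically zero. The same applies to the $F_i^0$.
\end{proof}

\begin{lemma}\label{basis}
A polynomially integrable system has pure integrals $F=(F_1,\dots,F_N)$ such that $dF^0$ has rank $N$ at some point, and $\ker dF$ is isotropic wherever $dF$ has rank $N$.
\end{lemma}

\begin{proof}
Choose pure integrals whose exponents form a basis in the span of the exponents of all polynomial integrals. By Lemma~\ref{count}(c) they have the first property and are algebraically independent.

Let $G$ be any polynomial integral. By Lemma~\ref{count}(b) there is a non-trivial polynomial relation $\mathcal R(F,G)=0$. Take one of the least degree in $G$. Then $\mathcal R_G(F,G)$ is a non-zero polynomial integral, so its zero set is nowhere dense. Hence $dG$ is a combination of the $dF_i$ on a dense set, and by continuity wherever $dF$ has rank $N$. At these points $\ker dF$ is the common kernel of the differentials of all polynomial integrals. It is isotropic at a dense set of them, and hence at all of them.
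\end{proof}

\begin{proof}[Proof of Theorem~\ref{restriction}]
Take $F$ from Lemma~\ref{basis}. Let $\mathcal U\subset T^*S\times\mathbb R^{2k}$ be the set where $dF^0$ has rank $N$ and $\partial F^0/\partial Z$ has its maximal rank. It is open and invariant under the limit flow.

It is also dense. Indeed, consider the interior of the set where a given one of the two ranks is not maximal. This interior is invariant. The minors are polynomial in $(p,Z)$, so together with a point it contains all points with the same $q$. Since any two points of $S$ are joined by a geodesic, it must be empty.

The complement of $\mathcal U$ is the zero set of a function polynomial in $(p,Z)$, made of the squares of the minors with a partition of unity on $S$. Let $\Delta$ be the sum of the squares of its coefficients as a polynomial in $Z$. Then $\{\Delta\neq0\}=\pi(\mathcal U)$, and this set is invariant.

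By the definition of $\mathcal U$, the level sets of $F^0$ in $\mathcal U$ are manifolds, on which $\pi$ has constant rank. Put $\mathcal T(z)=\pi_*\ker dF^0(z)$. We claim that
\begin{equation}\label{tangent}
X_\varphi(\pi z)\in\mathcal T(z)\qquad\text{for all }z\in\mathcal U .
\end{equation}

The set $\mathcal Z\subset\mathcal U$ where (\ref{tangent}) fails is open and invariant. Suppose that it is non-empty. Then it contains a point $z$ such that the closure $\Theta$ of the trajectory of $\pi z$ is invariant under the flow of $X_\varphi$. Let
\[
\mathcal B=\pi\big(\mathcal Z\cap\{F^0=F^0(z)\}\big).
\]
A point $x'$ belongs to $\mathcal B$ if and only if a certain system of polynomial equations and inequalities in $Z$ has a solution, and locally the coefficients of this system are continuous functions of $x'$. By the Tarski--Seidenberg theorem \cite{BCR}, $\mathcal B$ is a finite union of locally closed sets. It contains the trajectory of $\pi z$, which is dense in $\Theta$. So one of these locally closed sets is dense in a non-empty open part of $\Theta$, and therefore contains such a part. In particular, $\mathcal B$ contains an arc of a trajectory of $X_\varphi$. This arc is not a point, because $X_\varphi\neq0$ on $\pi(\mathcal Z)$.

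On the other hand, by the constant rank theorem $\mathcal B$ is a countable union of submanifolds, to which $X_\varphi$ is nowhere tangent. Each of them meets the arc in isolated points, so the arc is countable. This contradiction proves (\ref{tangent}).

Now let $x$ be a periodic point of period $\tau$ with $\Delta(x)\neq0$, and let $z\in\mathcal U$ lie over $x$. The set
\[
\Sigma=\{z'\in\mathcal U:\ \pi z'=x,\ F^0(z')=F^0(z)\}
\]
is a semi-algebraic manifold, so it has finitely many connected components. They are permuted by $\Psi_0^\tau$. Hence for some $j\geq1$ there is a smooth path $\sigma(s)$, $0\leq s\leq1$, in $\Sigma$ from $z$ to $\Psi_0^{j\tau}z$. By (\ref{tangent}) there is a smooth vector field $\zeta(s)\in\ker dF^0$ along this path with $\pi_*\zeta=X_\varphi(x)$.

The points $z$ and $\Psi_\delta^{j\tau}z$ lie on the same level of $F^\delta$. By the implicit function theorem, for small $\delta$ they are joined in the regular part of this level by a path $\sigma^\delta$, which is smooth in $(s,\delta)$ and satisfies $\sigma^0=\sigma$. Likewise $\zeta$ extends to a field $\zeta^\delta\in\ker dF^\delta$ along $\sigma^\delta$. For $x^\delta=\pi\sigma^\delta$ we have
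\[
\partial_sx^\delta=O(\delta),\qquad \pi_*\zeta^\delta=X_\varphi(x^\delta)+O(\delta).
\]
For $\delta>0$ the level is isotropic with respect to $\omega_\delta$, so (\ref{scaled}) gives
$\omega_S(\pi_*\zeta^\delta,\partial_sx^\delta)=O(\delta^2)$.
It follows that $\partial_s\varphi(x^\delta)=O(\delta^2)$, and so
\[
\varphi(\pi\Psi_\delta^{j\tau}z)-\varphi(x)=O(\delta^2).
\]
By (\ref{xdot}) the left hand side equals $\delta j\int_0^\tau\{\varphi,V_S\}\,dt+O(\delta^2)$. This proves (\ref{poincare}).
\end{proof}

\section{Euler top in complex time}

We now take $S=SO(3)$ with the metric of the Euler top with inertia tensor
\[
I=\diag(a_1^{-1},a_2^{-1},a_3^{-1}),\qquad 0<a_1<a_2<a_3 .
\]
Identifying vectors with skew-symmetric matrices, we write the equations of motion as
\[
\dot M=M\times\Omega,\qquad\dot g=g\Omega,\qquad\Omega_i=a_iM_i .
\]
They have the integrals $m=gM$ (the vector of angular momentum in space), $K=(M,M)$ and $E=(M,\Omega)$. Put
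\[
c=E/K,\qquad R(u)=(u-a_1)(u-a_2)(u-a_3).
\]
We allow complex $M$ and $t$, with the bilinear scalar product. All solutions $M(t)$ are meromorphic. We call $M$ \emph{generic} if $K\neq0$ and $R(c)\neq0$.

Let us recall Jacobi's solution (see e.g. \cite{Whittaker}) in a convenient form. For generic $M$ with $K=1$ the substitution
\begin{equation}\label{jacobi}
M_i^2=\frac{R(c)}{(c-a_i)R'(a_i)}\,\frac{u-a_i}{u-c}\qquad\text{gives}\qquad\dot u^2=4(c-u)R(u).
\end{equation}
Thus $u(t)$ is an elliptic function of order two. The poles of $M$ are the zeros of $u-c$, and they form one coset of the period lattice of $u$.

The vector $n=\Omega-cM$ is orthogonal to $M$ and satisfies
\[
(n,n)=\frac{R(c)}{u-c},\qquad(\dot n+\Omega\times n,\,M\times n)=R(c)+c\,(n,n)=u\,(n,n).
\]
The second relation says that $gn$ turns about $m$ with angular velocity $u$. Therefore
\begin{equation}\label{frame}
g(t)=g_0\exp(\psi e_3)\,N^{-1},\qquad\dot\psi=u,\qquad g_0e_3=m,
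\end{equation}
where $g_0$ is constant and $N$ has the columns $n/|n|$, $M\times n/|n|$, $M$. At a pole of $M$ the function $|n|=\sqrt{(n,n)}$ has a simple pole, so $g(t)$ is meromorphic there. At all other points $g(t)$ is holomorphic, as a solution of a linear equation.

Let $\gamma$ be a closed contour in the $u$-plane on which $\sqrt{(E-uK)R(u)}$ is single-valued and non-zero, and put
\[
\tau=\oint_\gamma\frac{du}{\sqrt{(E-uK)R(u)}},\qquad
\kappa=\oint_\gamma\frac{u\,du}{\sqrt{(E-uK)R(u)}} .
\]
Then $\tau$ is twice a period of $u$. From (\ref{jacobi}), (\ref{frame}) and homogeneity we get, for all generic $M$,
\begin{equation}\label{monodromy}
M(t+\tau)=M(t),\qquad g(t+\tau)=e^{\kappa m}g(t).
\end{equation}
The angle $\theta=\kappa\sqrt K$ of this rotation depends only on $c$ and $\gamma$.

For real motions with $a_1<c<a_2$ the real period corresponds to a contour around $[a_2,a_3]$. For $a_2<c<a_3$ it corresponds to a contour around $[a_1,a_2]$. In both cases $\theta(c)$ is analytic and tends to infinity as $c\to a_2$, so $\theta/2\pi$ is irrational for a dense set of $c$. Since the Hamiltonian flow of $K$ is the rotation about $m$, \emph{the integral $K$ is admissible.}

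\begin{prop}\label{euler}
If a smooth function $V$ on $SO(3)$ satisfies the conclusion of Theorem~\ref{restriction} with $\varphi=K$, then $V(g)=\tr(Ig^{-1}Ag)+\const$ for some symmetric matrix $A$.
\end{prop}

Let $\rho$ be the irreducible complex representation of $SO(3)$ of dimension $2\ell+1$, $\ell\geq1$. We use the same letter for the representation of $so(3)$ and put $L_i=\rho(e_i)$. The eigenvalues of $\rho(M)$ are $ik\sqrt K$, where $k=-\ell,\dots,\ell$. For a vector $v$ of this representation put
\[
f(t)=\rho(g(t))v .
\]
In the next two lemmas we assume that
\begin{equation}\label{zero}
\rho(m)\oint f(t)\,dt=0
\end{equation}
for all real periodic motions with $c\in(a_1,a_2)$ outside a finite set. As in Kozlov's treatment of the heavy top \cite{Kozlov83}, we use the resonances which accumulate at the separatrix.

\begin{lemma}\label{residues}
For every generic complex solution, all residues of $\rho(m)f(t)$ are zero.
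\end{lemma}

\begin{proof}
Let $\mathcal D$ be the group of diagonal matrices in $SO(3)$. Its elements $\sigma$ act on solutions by $(g,M)\mapsto(g\sigma,\sigma M)$, so the condition (\ref{zero}) on $v$ is $\mathcal D$-invariant. We may therefore assume that $\rho(\sigma)v=\pm v$ for all $\sigma\in\mathcal D$. We may also assume that $K=1$. Fix $k\neq0$, and let $f_k$ be the component of $f$ in the eigenspace $\rho(m)=ik$.

For a period $\omega$ of $u$ we have $M(t+\omega)=\sigma M(t)$ with $\sigma\in\mathcal D$. Hence $g(t+\omega)$ differs from $g(t)\sigma$ by a constant rotation about $m$, and
\[
f_k(t+\omega)=\chi(\omega)f_k(t)
\]
with a constant $\chi(\omega)\neq0$.

Take real solutions depending continuously on $c\in(a_1,a_2)$, and let $\omega$ be the real period of $u$. Then $\chi(\omega)$ is continuous in $c$ and $\chi(\omega)^2=e^{ik\theta(c)}$. So $\chi(\omega)=1$ for an infinite sequence $c_j\to a_2$. For $c=c_j$ the motion is periodic, and for large $j$ condition (\ref{zero}) gives $\int_0^\omega f_k\,dt=0$. Integrate $f_k$ around a period parallelogram with one side on the real axis. The two horizontal sides give zero and the other two cancel. There is at most one pole inside, so its residue is zero.

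Now let $c$ be arbitrary with $R(c)\neq0$, and let $t_0$ be a pole of $M$. Since $u(t_0)=c$ and $\dot u(t_0)=0$, the Taylor coefficients of $u$ at $t_0$ are polynomial in $c$. By (\ref{jacobi}),
\[
M_i^2\sim-\frac{1}{R'(a_i)(t-t_0)^2},\qquad(n,n)\sim-\frac1{(t-t_0)^2},
\]
with leading coefficients independent of $c$. The possible choices of the signs of $M_i$ are permuted by $\mathcal D$, which changes $f$ only by a sign. If we normalise $\psi(t_0)=0$, all Laurent coefficients of $\exp(\psi e_3)N^{-1}$ are therefore rational in $c$. By (\ref{frame}), the residue of $\rho(g_0)^{-1}f_k$ is a rational function of $c$. It vanishes at infinitely many $c_j$, so it is identically zero.
\end{proof}

\begin{lemma}\label{linear}
There is a linear function $W(M)$, with $W(M)\in\im\rho(M)$ for $K\neq0$, such that
\begin{equation}\label{cohom}
\dot W+\rho(\Omega)W=\rho(M)^2v,
\end{equation}
where the dot is the derivative along the Euler equations.
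\end{lemma}

\begin{proof}
For each $(E,K)\neq(0,0)$ choose a contour $\gamma$ closely surrounding the following segment:
\[
\begin{array}{ll}
[a_1,a_2] & \text{if } K=0,\text{ or } c\notin\mathbb R,\text{ or } c<a_1,\text{ or } c=a_3;\\[2pt]
\text{the segment between } a_2 \text{ and } c & \text{if } a_1<c<a_3;\\[2pt]
{[a_2,a_3]} & \text{if } c>a_3\text{ or } c=a_1 .
\end{array}
\]
On all these segments $u>0$. So $\kappa\neq0$ when $K=0$. Moreover,
\begin{equation}\label{nonreal}
\operatorname{Im}\theta\neq0\qquad\text{if }K\neq0,\ c\neq a_1,a_3 .
\end{equation}
Indeed, for $c\neq a_2$ the angle $\theta$ is twice the integral of $u\,((c-u)R(u))^{-1/2}$ over the segment. Inside the segment $(c-u)R(u)$ is either non-real or negative, so the imaginary part of the integrand keeps its sign. For $c=a_2$ we have $\theta=\pm2\pi ia_2/\sqrt{-R'(a_2)}$, where $R'(a_2)<0$. The same argument shows that, for the contours chosen at $c=a_1,a_3$, the angle $\theta$ is non-real at nearby non-real $c$.

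Let $M$ be generic. Consider the solution with $M(0)=M$ and $g(0)=1$, so that $m=M$. By Lemma~\ref{residues} the function $\rho(m)^2f$ has single-valued primitives. By (\ref{nonreal}) the operator $e^{\kappa\rho(m)}-1$ is invertible on $\im\rho(m)$. So, by (\ref{monodromy}), there is exactly one primitive $\Phi(t)$ with values in $\im\rho(m)$ such that
\begin{equation}\label{primitive}
\Phi(t+\tau)=e^{\kappa\rho(m)}\Phi(t).
\end{equation}
For any other contour, $e^{-\kappa'\rho(m)}\Phi(t+\tau')$ is again such a primitive. Hence (\ref{primitive}) holds for all contours.

Define $W(M)=\Phi(0)$. By uniqueness $\Phi(t)=\rho(g(t))W(M(t))$, which gives (\ref{cohom}). Also by uniqueness, $W$ is homogeneous of degree one. For any contour for which $h(\lambda)=\lambda^2/(e^{\kappa\lambda}-1)$ is regular on the spectrum of $\rho(M)$, we have
\begin{equation}\label{formula}
W(M)=h(\rho(M))\int_0^\tau f(t)\,dt .
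\end{equation}

Take any $M_0$ with $(E,K)\neq(0,0)$, and fix the contour chosen for it. Near $M_0$ the quantities $\tau$ and $\kappa$ are holomorphic, and the relation $M(t+\tau)=M(t)$ holds by continuity. The integral in (\ref{formula}), taken along a path avoiding the poles of the solution through $M_0$, is holomorphic as well. Since $\kappa\neq0$ for $K=0$, and by (\ref{nonreal}), formula (\ref{formula}) extends $W$ holomorphically to $M_0$, unless $c=a_1$ or $c=a_3$. In these two cases the denominators $e^{ik\theta(c)}-1$ vanish at most to a finite order. Thus for some $r,r'\geq0$ the function
\[
B(M)=(E-a_1K)^r(E-a_3K)^{r'}\,W(M)
\]
is holomorphic outside the four lines $E=K=0$ in $\mathbb C^3$. By Hartogs' theorem and homogeneity it is a polynomial. By continuity, $B(M)\in\im\rho(M)$ whenever $K\neq0$.

It remains to remove the two factors. Suppose that $r>0$. Then by (\ref{cohom}) the vector $\rho(g(t))B(M(t))$ is constant along the solutions with $E=a_1$, $K=1$. For these solutions
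\[
\dot M_1^2=-R'(a_1)(1-M_1^2)^2,\qquad R'(a_1)>0 .
\]
So, for almost all initial data, $M(t)$ has no poles on the imaginary axis and tends exponentially to $\pm e_1$ at both ends of it. Write $g(t)=e^{a_1tm}g_1(t)$ with $g(0)=1$. Then $\dot g_1=g_1(\Omega-a_1M)$, where $\Omega-a_1M$ decays exponentially, so $g_1$ is bounded on $i\mathbb R$. Hence
\[
e^{-a_1t\rho(m)}B(m)=\rho(g_1(t))B(M(t))
\]
is bounded on $i\mathbb R$. As the eigenvalues of $\rho(m)$ are $ik$ and $a_1\neq 0$, this forces $B(m)\in\ker\rho(m)$. But $B(m)\in\im\rho(m)$, so $B(m)=0$.

Thus $B$ vanishes on the two planes $E=a_1K$ and is divisible by $E-a_1K$. The same argument applies to $a_3$. We may therefore take $r=r'=0$, and $W$ is a homogeneous polynomial of degree one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{euler}]
We first get rid of $\Delta$. For $c\in(a_1,a_2)$ let $C_c$ be the real cone $E=cK$ without its vertex. Consider the interior, relative to $SO(3)\times C_c$, of the zero set of $\Delta$. Since the cone is an irreducible quadric, this interior has the form $O\times C_c$. It is invariant under the flow. So $O$ is invariant under right multiplication by all $g(t)$ with $g(0)=1$, $M(0)\in C_c$, $t\in\mathbb R$. This set of elements is closed under inversion, and it generates $SO(3)$, because the initial velocities span $so(3)$. Hence $O$ is empty or is the whole group.

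The second case occurs for only finitely many $c$, as $\Delta$ is a non-zero polynomial in $M$. For all other $c$ the set $\Delta\neq0$ is dense in $SO(3)\times C_c$. If there are periodic motions on such a level, then by (\ref{monodromy}) all motions on it are periodic, with a period proportional to $K^{-1/2}$. So (\ref{poincare}) holds for all of them by continuity.

The condition on $V$ so obtained is linear, closed, and invariant under left translations. By the Peter--Weyl theorem it is enough to study it for the matrix elements $\langle\xi,\rho(g)v\rangle$ with a fixed $v$ and all $\xi$. For them it is exactly (\ref{zero}).

Let $W=\sum M_iw_i$ be the function from Lemma~\ref{linear}. The coefficient of $M_i^2$ in (\ref{cohom}) gives $a_iL_iw_i=L_i^2v$. Since $w_i\in\im L_i$, we get $a_iw_i=L_iv$. The coefficient of $M_1M_2$ now gives
\[
(a_2-a_1)w_3+a_1L_1w_2+a_2L_2w_1=a_2L_1w_2+a_1L_2w_1,
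\]
that is, $w_3=L_1w_2-L_2w_1$, and similarly for the cyclic permutations. Thus $W$ is a 1-cocycle of $so(3)$. By Whitehead's lemma $w_i=L_iw$ for some $w$, and so
\begin{equation}\label{vw}
L_iv=a_iL_iw,\qquad i=1,2,3 .
\end{equation}

Realise $\rho$ in spherical harmonics of degree $\ell$ on the sphere $x_1^2+x_2^2+x_3^2=1$. Then (\ref{vw}) says that $v-a_iw=t_iP_\ell(x_i)$, where $P_\ell$ is the Legendre polynomial and $t_i$ are constants. Eliminating $v$ and $w$, we obtain
\[
(a_2-a_3)t_1P_\ell(x_1)+(a_3-a_1)t_2P_\ell(x_2)+(a_1-a_2)t_3P_\ell(x_3)=0 .
\]
The values of the three functions $P_\ell(x_i)$ at $e_1,e_2,e_3$ form a matrix with determinant $(1-P_\ell(0))^2(1+2P_\ell(0))$. We have $P_2(0)=-1/2$, and $|P_\ell(0)|\leq3/8$ for all other $\ell\geq1$. So for $\ell\neq2$ all $t_i$ vanish and $v=0$.

For $\ell=2$ the matrix has rank two, so the solutions of (\ref{vw}) form a space of dimension at most one. In the realisation by traceless symmetric matrices, a non-zero solution is given by the traceless parts of $v=I$ and $w=-(\det I)I^{-1}$. This proves the proposition.
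\end{proof}

\section{Integrable potentials in $d$ dimensions}

We are now ready to prove the main result.

\begin{theorem}\label{main}
Let the mass tensor $J$ of a $d$-dimensional rigid body have at least three distinct eigenvalues, and let $V$ be a smooth function on $SO(d)$. The following are equivalent:
\begin{itemize}
\item[(i)] the motion in the potential $V$ is Liouville integrable with integrals polynomial in momenta;
\item[(ii)] it is polynomially integrable in the sense of Section 2;
\item[(iii)] $V(g)=\frac12\tr(Jg^{-1}Ag)+\const$ for some real symmetric matrix $A$.
\end{itemize}
\end{theorem}

Let $E_{ij}=e_ie_j^\top-e_je_i^\top$, so that $[E_{ij},E_{jk}]=E_{ik}$ for distinct $i,j,k$. We write $L_{ij}$ both for the left-invariant vector field $E_{ij}$ on $SO(d)$ and for the action of $E_{ij}$ in a representation. These agree on matrix elements: $L_{ij}\langle\xi,\rho(g)v\rangle=\langle\xi,\rho(g)L_{ij}v\rangle$.

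\begin{lemma}\label{casimir}
Suppose that an irreducible complex representation of $SO(d)$ contains a vector $p\neq0$ such that, for some $j\neq k$ and all $a,b\notin\{j,k\}$,
\[
L_{jk}^2p=-4p,\qquad L_{aj}^2p=L_{ak}^2p=-p,\qquad L_{ab}p=0 .
\]
Then it is the representation in traceless symmetric matrices.
\end{lemma}

\begin{proof}
The Casimir operator $-\sum_{a<b}L_{ab}^2$, with the sum over all pairs of indices, acts on $p$ as $4+2(d-2)=2d$. In the representation with highest weight $\lambda$ it equals $\sum_s\lambda_s(\lambda_s+d-2s)$, where every term with $\lambda_s\neq0$ is positive. The first relation implies that $\lambda_1\geq2$, so the first term is already at least $2d$. Hence $\lambda=(2,0,\dots,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (i) implies (ii). Assume (ii).

Call a triple $i,j,k$ \emph{good} if $J_i,J_j,J_k$ are distinct. The subalgebra $so(3)$ spanned by $E_{ij},E_{jk},E_{ik}$ is preserved by the inertia operator, and hence by the Euler equations. So all left cosets of the corresponding subgroup $SO(3)$ are totally geodesic. Their normal bundles are trivialised by left translations. Each coset is an Euler top with the distinct moments of inertia $J_j+J_k$, $J_i+J_k$, $J_i+J_j$.

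By Theorem~\ref{restriction} and Proposition~\ref{euler}, on every such coset
\[
V(gh)=\tfrac12(J_iP_{ii}+J_jP_{jj}+J_kP_{kk})+\const,\qquad P=h^{-1}A_gh,\quad h\in SO(3),
\]
where the symmetric $3\times3$ matrix $A_g$ and the constant depend on $g$ and on the triple. For $J_i\neq J_j$ put
\[
p_{ij}=p_{ji}=\frac{L_{ij}V}{J_j-J_i}.
\]
On the coset we have $p_{ij}=P_{ij}$. Therefore, for every good triple, the following identities hold on the whole of $SO(d)$:
\begin{equation}\label{relations}
L_{ij}p_{jk}=p_{ik},\qquad L_{ij}^2p_{jk}=-p_{jk},\qquad L_{ij}^2p_{ij}=-4p_{ij}.
\end{equation}
They hold for every orthonormal eigenbasis of $J$.

Expand $V$ in the matrix elements $\langle\xi,\rho(g)v\rangle$, where $\rho$ runs over the irreducible representations and $\xi$ over a basis of the dual space. The identities (\ref{relations}) pass to each coefficient $v$. From now on $v\neq0$ is such a coefficient in a non-trivial representation, and $p_{ij}=L_{ij}v/(J_j-J_i)$.

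We claim that
\begin{equation}\label{disjoint}
L_{lb}p_{jk}=0\qquad\text{for every good triple } j,k,l\text{ and every }b\notin\{j,k,l\}.
\end{equation}
There are three cases.

\emph{Case 1: the four eigenvalues are distinct.} Rename the four indices as $i,j,k,l$, and put
\[
r_1=L_{ij}p_{kl},\qquad r_2=L_{jk}p_{il},\qquad r_3=L_{ki}p_{jl}.
\]
Applying $L_{ki}=[L_{ij},L_{kj}]$ to $p_{jl}$ and using (\ref{relations}), we get $r_3=r_1+r_2$. The cyclic permutations of $i,j,k$ give $r_1=r_2+r_3$ and $r_2=r_3+r_1$. So all three vectors vanish.

\emph{Case 2: $J_b=J_l$.} Put $X=L_{lj}$, $Y=L_{bj}$, $p=p_{jk}$. We may replace $e_l$ by any unit vector in the plane of $e_l,e_b$. So $(X\cos s+Y\sin s)^2p=-p$ for all $s$, and
\[
(XY+YX)p=0,\qquad(X\pm iY)^2p=0 .
\]
The operators $X\pm iY$ are the raising and lowering operators of the algebra $so(3)$ spanned by $X$, $Y$ and $L_{lb}=[Y,X]$. In its irreducible representation of dimension $2\ell+1$, a vector annihilated by the squares of both operators has only weights $\mu$ with $\ell-1\leq\mu\leq1-\ell$ and $|\mu|\leq\ell$. This leaves only $\mu=0$. Hence $L_{lb}p=0$. It follows also that $YXp=0$.

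\emph{Case 3: $J_b=J_j$} (the case $J_b=J_k$ is symmetric). Apply the last conclusion of Case 2 to the vector $p_{lk}$ and the pair of indices $j,b$. This gives $L_{bl}p_{jk}=L_{bl}L_{jl}p_{lk}=0$.

This proves (\ref{disjoint}). The $E_{jk}$ with $J_j\neq J_k$ generate $so(d)$, so some $p=p_{jk}$ is non-zero. Complete $j,k$ to a good triple $j,k,l$. The $E_{lb}$ with $b\notin\{j,k,l\}$ generate the algebra $so(d-2)$ fixing $e_j$ and $e_k$. So by (\ref{disjoint}) the vector $p$ is $SO(d-2)$-invariant. Rotating $e_l$ into $e_a$, we obtain $L_{aj}^2p=L_{ak}^2p=-p$ for all $a\notin\{j,k\}$. By Lemma~\ref{casimir}, $v$ is a traceless symmetric matrix.

The last identity in (\ref{relations}) reads $L_{ij}(L_{ij}^2+4)v=0$. It implies that $v_{il}=0$ for $l\notin\{i,j\}$. For any $i\neq l$ there is $j\neq l$ with $J_j\neq J_i$, so $v$ is diagonal. The first identity in (\ref{relations}) now says that the points $(J_i,v_{ii})$, $(J_j,v_{jj})$, $(J_k,v_{kk})$ are collinear for every good triple. Fix one good triple. Every other index forms a good triple with two of its elements, so all $d$ points are collinear. Thus $v$ is proportional to the traceless part of $J$, and (iii) follows.

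Finally, assume (iii). For generic $J$ and $A$, (i) is the theorem of Reyman and Bogoyavlenskij. For the remaining values we pass to a limit of commutative algebras, an idea used by Vinberg \cite{Vinberg} in another setting.

Let $n=d(d-1)/2$, and approximate $(J,A)$ by a sequence of generic pairs. For each of them take the space of polynomials of degree at most $D$ in the $n$ commuting integrals. It has dimension $\binom{D+n}{n}$. It lies in the finite-dimensional space of functions on $T^*SO(d)$ which are polynomials of degree at most $2dD$ in the entries of $g$ and $M$. By the compactness of the Grassmannians and a diagonal argument, along a subsequence these spaces converge for every $D$ to spaces $\mathcal E_D$ of the same dimension.

The elements of $\sum_D\mathcal E_D$ commute with $H$ and with each other. By Lemma~\ref{count}(b) with $S=Q$, there are $n$ of them with linearly independent exponents. By Lemma~\ref{count}(c) these are independent at some point. Being analytic, they are independent almost everywhere. This proves (i).
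\end{proof}

For example, a top with at least three distinct $J_i$ is never polynomially integrable in a non-zero linear potential $V=\tr(Bg)$, which describes the action of any number of constant fields.

Adler and Veselov \cite{AV} showed that the equations (\ref{motion}) with $\beta=J$, $M=J\Omega+\Omega J$ are the reduction $C=J$, $F=\Omega$, $B=P$ of the period-one matrix dressing chain
\[
CF'+F'C=[C,F^2+B],\qquad B'=[B,F].
\]
So Theorem~\ref{main} says that \emph{this reduction contains all polynomially integrable tops in smooth potential fields whose mass tensor has at least three distinct eigenvalues.}

\section{General diagonal inertia operators}

Theorem~\ref{restriction} does not require the free motion to be known, so we can treat the inertia operator as an unknown too.

\begin{theorem}\label{general}
Let $d\geq3$, let the numbers $I_{ij}>0$, $i<j$, be pairwise distinct, and let $V$ be a non-constant smooth function on $SO(d)$. The system (\ref{ham}) is polynomially integrable if and only if $I_{ij}$ and $V$ have the form (\ref{manakov}). In this case it is Liouville integrable with polynomial integrals.
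\end{theorem}

\begin{proof}
The systems (\ref{manakov}) are Liouville integrable by the limit argument of the previous section, applied to $(\alpha,A)$.

Conversely, suppose that (\ref{ham}) is polynomially integrable. The cosets of every coordinate subgroup $SO(3)$ are totally geodesic Euler tops with distinct moments $I_{jk},I_{ik},I_{ij}$, so Theorem~\ref{restriction} and Proposition~\ref{euler} apply to them. Let $v\neq0$ be a coefficient of $V$ in a non-trivial irreducible representation $\rho$, and put $p_{ij}=L_{ij}v$. As before,
\begin{equation}\label{relations2}
L_{ij}^2p_{jk}=-p_{jk},\qquad L_{ij}^2p_{ij}=-4p_{ij}
\end{equation}
for all distinct $i,j,k$.

Define a 1-cochain $W$ of $so(d)$ by $W(E_{ij})=I_{ij}L_{ij}v$. By (\ref{vw}) it is closed on every coordinate subalgebra $so(3)$. So its coboundary $\Xi=dW$ vanishes on all pairs $E_{ij},E_{jk}$ with a common index. For four distinct indices we have
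\[
\Xi(E_{ij},E_{kl})=(I_{kl}-I_{ij})L_{ij}L_{kl}v .
\]
In the identity $d\Xi(E_{ik},E_{ij},E_{kl})=0$ only one term survives, and it gives $L_{ik}\Xi(E_{ij},E_{kl})=0$. Thus the vector $L_{ij}L_{kl}v$ is annihilated by $L_{ik}$. Similarly it is annihilated by $L_{jk}$, and hence by $L_{ij}$. It also lies in the image of the semisimple operator $L_{ij}$, so it is zero.

Together with (\ref{relations2}) and Lemma~\ref{casimir}, this shows that $v$ is a traceless symmetric matrix. The second identity in (\ref{relations2}) makes it diagonal: $v=\diag(\beta_1,\dots,\beta_d)$.

Moreover $\Xi=0$, so by Whitehead's lemma $W(E_{ij})=L_{ij}w$ for some symmetric matrix $w$. Comparing the $(i,j)$ entries, we get
\[
I_{ij}(\beta_i-\beta_j)=\alpha_i-\alpha_j,\qquad\alpha_i=w_{ii}.
\]
In particular,
\[
I_{ij}(\beta_i-\beta_j)+I_{jk}(\beta_j-\beta_k)+I_{ki}(\beta_k-\beta_i)=0 .
\]
Since $I_{jk}\neq I_{ki}$, this determines every $\beta_k$ from $\beta_i$ and $\beta_j$. If $\beta_i=\beta_j$, then all $\beta_k$ are equal and $v=0$. So the $\beta_i$ are distinct, and $v$ is determined by the $I_{ij}$ up to a factor. The equations are real, so $\alpha$ and $\beta$ can be chosen real. All non-constant terms in the expansion of $V$ have coefficients proportional to this $\beta$, which gives (\ref{manakov}).
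\end{proof}

\section{Concluding remarks}

Our results concern integrals which are polynomial in momenta and defined on the whole phase space. They do not exclude integrability on a special level of a Noether integral, or with non-polynomial integrals. It would be interesting to know whether every potential other than (\ref{quad}) leads to positive topological entropy at high energies.

We have not treated mass tensors with at most two distinct eigenvalues. All coordinate three-dimensional subsystems are then symmetric tops, which have no separatrices, and the argument of Section 4 does not apply. The answer in this case must include the tops of Lagrange and Kovalevskaya type from \cite{Belyaev, Ratiu, RSTS}. Another natural problem is to allow gyroscopic forces, as in \cite{DGJ}.

Finally, Theorem~\ref{restriction} applies to any configuration space with a good supply of totally geodesic submanifolds. A natural next case is the top on the unitary group $U(d)$, which corresponds to the reduction $F=-F^*$, $B=B^*$, $C=C^*$ of the matrix dressing chain.

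\end{document}
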